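\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\cS}{\mathsf{S}}
\newcommand{\rd}{\mathrm{d}}

\begin{document}
\title[Complexity of recurrent RWRS]{Relative and absolute complexity of recurrent random walks in random scenery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the relative complexity of a random walk in random scenery for every recurrent random walk on $\ZZ^d$. We then dispense with the base factor: if the jumps satisfy $\PP(|\xi|>r)=O(1/\log^2 r)$, the scenery entropy times the expected size of the range is, up to asymptotic equivalence, an isomorphism invariant. This covers planar and Cauchy walks. The tail condition is optimal, since under any weaker bound there is a recurrent walk for which all finite-valued i.i.d.\ sceneries give the same Bernoulli shift. The main step is to recover the scenery from a sparse random set of times at which the position of the walk is cheap to describe.
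\end{abstract}
\maketitle

\section{Introduction}

Entropy classifies Bernoulli shifts \cite{Orn}, but it does not see information that accumulates at a sublinear rate. Ferenczi \cite{Fer} and Katok and Thouvenot \cite{KT} measured such information by counting Hamming balls. Aaronson \cite{Aar} relativised this count to a factor and applied it to random walks in random scenery (RWRS).

Informally, an RWRS is built from a random walk $S_n=\xi_1+\dots+\xi_n$ on $\ZZ^d$ and an independent stationary colouring $(C_x)$ of $\ZZ^d$ with entropy $h$. It is the process $(\xi_{n+1},C_{S_n})$. Its first $n$ symbols reveal the colours on the range $R(n)$ of the walk, and these should carry about $h\,\#R(n)$ units of information. For a recurrent walk this is $o(n)$. Aaronson showed that the complexity relative to the jumps detects this term when the walk is attracted to a symmetric stable law of index in $(1,2]$. Deligiannidis and Kosloff \cite{DK} did so for planar walks of finite variance and for Cauchy walks, where $\#R(n)\sim cn/\log n$. They deduced that $ch$ is preserved by isomorphisms \emph{which respect the factor generated by the jumps}.

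Less is known about arbitrary isomorphisms. Kalikow \cite{Kal} proved that the RWRS of the simple random walk on $\ZZ$ is not Bernoulli. For i.i.d.\ sceneries, den Hollander and Steif \cite{dHS} extended this to recurrent walks that have a moment of positive order and satisfy a technical condition, which they conjectured to be automatic (see also \cite[Theorem 2.3 and Question 1]{dHS2}). The invariance of $h$ was proved for one-sided, one-dimensional systems in \cite{HHR,Ball}. For invertible systems it is a theorem of Austin \cite{Aus}, which treats one-dimensional diffusive cocycles satisfying an invariance principle for local times, among them the simple random walk. We know of no such result for planar or Cauchy walks.

In this paper we first extend the theorem of \cite{DK} to all recurrent walks, with no assumption on moments or scaling limits. We then show that the same quantity $h\,\EE\#R(n)$ can be read from the abstract transformation, without knowing the base, as soon as $\PP(|\xi|>r)=O(1/\log^2r)$ (Theorem \ref{thm:main}). Thus the constant $ch$ of \cite{DK} is preserved by all isomorphisms, and cannot increase under factor maps. It also follows that the theorem of den Hollander and Steif holds without their technical condition, and for every ergodic scenery of positive entropy. One might hope that recurrence alone is enough for these conclusions. Theorem \ref{thm:sharp} shows that it is not, and that the tail bound cannot be weakened at all.

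Our invariant is the amount of information one must reveal in order to make the blocks of a long name independent, up to a small Hamming error. It is an approximate form of Wyner's common information \cite{Wyn}. The idea of getting an invariant by making a mutual information insensitive to Hamming errors is Austin's \cite{Aus}; for mixtures of nearly product measures see also \cite{Aus2}. Cantor-like sets of times appear in \cite{Aus} too, in an argument that draws on \cite{Kal}. Here a single random Cantor set, independent of the walk, and an entropy count replace the induction over scales. From \cite{DK} we take the combination of the F\"olner property of the range with Kieffer's theorem. We treat only independent jumps, so our results do not include the Gibbs cocycles of \cite{Aus}.

Section \ref{sec:prelim} contains the definitions and Section \ref{sec:statement} the statements. The results on the random walk are in Section \ref{sec:range}, and the main theorem is proved in Section \ref{sec:proof}. Section \ref{sec:example} constructs the Bernoulli examples. Two estimates for the walk are proved in the Appendix.

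\section{Preliminaries}\label{sec:prelim}

We write $H$ for Shannon entropy and $I$ for mutual information. Intervals of time are intervals of integers. The letter $C$ denotes constants, which may depend on the law of the jumps.

\subsection{Relative complexity over a factor}
Let $T$ be an invertible measure preserving transformation of a standard probability space $(X,\BB,m)$. For a countable partition $\alpha$, let $\alpha(x)$ be the atom containing $x$. The \emph{$\alpha$-name} of $x$ is the word $(\alpha(T^tx))_{0\le t<n}$. We write $\bar d_n$ for the normalised Hamming distance between words of length $n$. The $\bar d_n$-distance between two laws is the least expected distance over their couplings.

Let $B(n,\alpha,x,\epsilon)$ be the set of points whose name is at distance less than $\epsilon$ from that of $x$. Following \cite{Aar}, the \emph{relative complexity} over a factor $\CC\subset\BB$ is the random variable
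\[
\KK_\CC(\alpha,n,\epsilon)=\min\Big\{\#F:\ F\subset X,\ m\Big(\bigcup_{x\in F}B(n,\alpha,x,\epsilon)\,\Big|\,\CC\Big)>1-\epsilon\Big\}.
\]

\subsection{An absolute complexity}
Let $\alpha$ be finite and let $L$ be a power of $2$. The \emph{$L$-blocks} are the sets $[iL,(i+1)L)\cap[0,n)$. Define
\[
W(\alpha,n,L,\epsilon)=\inf I(V;U).
\]
The infimum is over pairs consisting of a random word $V\in\alpha^n$ and a random variable $U$, with values in a standard Borel space, such that
\begin{itemize}
\item the law of $V$ is within $\epsilon$, in $\bar d_n$, of the law of the $\alpha$-name;
\item the restrictions of $V$ to the $L$-blocks are conditionally independent given $U$.
\end{itemize}
For a sequence $\mathbf L=(L_n)$ of powers of $2$ tending to infinity and a positive sequence $a=(a_n)$, put
\[
\overline\WW(T;\mathbf L,a)=\sup_{\alpha\text{ finite}}\ \lim_{\epsilon\to0}\ \limsup_{n\to\infty}\frac{W(\alpha,n,L_n,\epsilon)}{a_n}.
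\]
Define $\underline\WW$ in the same way with $\liminf$, and write $\WW$ when the two agree.

\begin{lemma}\label{lem:inv}
The quantities $\overline\WW$ and $\underline\WW$ do not increase on passing to a factor. They vanish for Bernoulli shifts.
\end{lemma}
\begin{proof}
A partition of a factor lifts to a partition whose names have the same law. This gives the first claim.

For a Bernoulli shift, approximate $\alpha$, outside a set of measure $\epsilon/2$, by a function $f$ of the coordinates in $[-k,k]$. Put $V_t=f\circ T^t$ if $[t-k,t+k]$ lies in one $L_n$-block, and let $V_t$ be a fixed symbol otherwise. The blocks of $V$ are independent, so we may take $U$ constant. Hence $W(\alpha,n,L_n,\epsilon)=0$ for large $n$.
\end{proof}

\subsection{Entropy of $\ZZ^d$ actions}
Let $\cS$ be an ergodic measure preserving action of $\ZZ^d$ on a standard probability space $(Y,\nu)$. For a finite partition $\beta$ and a finite set $F\subset\ZZ^d$, let $\beta_F=\bigvee_{x\in F}\cS_x^{-1}\beta$. We call $\beta(\cS_xy)$ the \emph{colour} of $x$. Let $h(\cS,\beta)$ be the entropy of this colouring, and $h(\cS)=\sup_\beta h(\cS,\beta)$.

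Kieffer's Shannon--McMillan theorem \cite{Kie} says that $-\log\nu(\beta_{F_n}(y))/\#F_n\to h(\cS,\beta)$ in $L^1(\nu)$ along every F\"olner sequence $(F_n)$. It has the following uniform form. For each $\delta>0$ there are a finite set $K\subset\ZZ^d$ and $C_\delta<\infty$ such that, for all finite $F$,
\begin{equation}\label{eq:kieffer}
\int\big|\log\nu(\beta_F(y))+h(\cS,\beta)\#F\big|\,\rd\nu\le\delta\,\#F+C_\delta\,\#\{x\in F:\ x+K\not\subset F\}.
\end{equation}
Indeed, by Kieffer's theorem there are $K$ and $\eta>0$ such that the left side is at most $\delta\#F$ whenever the last set has at most $\eta\#F$ elements. For the remaining $F$, use the bound $2\#F\log\#\beta$.

\section{Random walks in random sceneries and statement of the main theorem}\label{sec:statement}

Let $\xi$ be a $\ZZ^d$-valued random variable. \emph{We assume throughout that the support of $\xi$ generates the group $\ZZ^d$ and that the random walk with jumps distributed as $\xi$ is recurrent.} Then $d\le2$, and the walk visits every site almost surely \cite{Spi}. The walk may be periodic.

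Let $\Omega=(\ZZ^d)^{\ZZ}$ carry the product $\PP$ of copies of the law of $\xi$. Let $\sigma$ be the shift, and $S_n=w_1+\dots+w_n$ for $w\in\Omega$. The RWRS with jump $\xi$ and ergodic scenery $(Y,\nu,\cS)$ is the transformation
\[
T(w,y)=(\sigma w,\cS_{w_1}y)\qquad\text{of }(Z,m)=(\Omega\times Y,\PP\times\nu).
\]
Its base factor is denoted by $\BB_\Omega$. Put
\[
R(n)=\{S_0,\dots,S_{n-1}\},\qquad b(n)=\EE\#R(n),\qquad g(n)=n/b(n).
\]
We consider two conditions on the jump.
\begin{description}
\item[B1] $\PP(|\xi|>r)=O(1/\log^2r)$ as $r\to\infty$.
\item[B2] $\sum_{j\ge0}\kappa_j<\infty$, where $\kappa_j=\big(H(S_{2^j})/b(2^j)\big)^{1/2}$.
\end{description}
Lemma \ref{lem:tail} shows that \textbf{B1} implies \textbf{B2}. Call a sequence $\mathbf L$ of powers of $2$ \emph{admissible} if
\[
L_n\to\infty,\qquad g(L_n)=o(g(n)),\qquad \frac n{L_n}H(S_{L_n})=o(b(n)).
\]

\begin{theorem}\label{thm:main}
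Let $T$ be an RWRS as above, and let $h=h(\cS)$.
\begin{itemize}
\item[(a)] If $h<\infty$, then for every countable generating partition $\alpha$ and every $\delta>0$,
\[
\lim_{\epsilon\to0}\limsup_{n\to\infty}\ \PP\Big(\big|\log\KK_{\BB_\Omega}(\alpha,n,\epsilon)-h\,\#R(n)\big|>\delta\, b(n)\Big)=0 .
\]
\item[(b)] Suppose that \textbf{B2} holds, as it does under \textbf{B1}. Then admissible sequences exist, and for each of them
\[
\WW(T;\mathbf L,b)=h\in[0,\infty].
\]
\end{itemize}
\end{theorem}

The walks treated in \cite{DK} are the following.
\begin{description}
\item[A1] Strongly aperiodic walks on $\ZZ$ with $\EE e^{it\xi}=1-\gamma|t|+o(|t|)$, $\gamma>0$. Put $c=\pi\gamma$.
\item[A2] Centred, strongly aperiodic walks on $\ZZ^2$ with finite nonsingular covariance $\Sigma$, and the simple random walk on $\ZZ^2$. Put $c=2\pi\sqrt{\det\Sigma}$.
\end{description}
In both cases $\#R(n)\sim cn/\log n$ almost surely and in mean. For these walks, part (a) is the main theorem of \cite{DK}, with the limits taken in the order $n\to\infty$, $\epsilon\to0$.

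\begin{corollary}\label{cor:main}
Let $T_1,T_2$ be RWRS with scenery entropies $h_1,h_2$, and suppose that $T_2$ is a factor of $T_1$. The factor map need not respect the bases.
\begin{itemize}
\item[(a)] If the jumps have the same law and satisfy \textbf{B2}, then $h_2\le h_1$.
\item[(b)] If each jump satisfies \textbf{A1} or \textbf{A2}, then $c_2h_2\le c_1h_1$.
\item[(c)] If both jumps satisfy \textbf{B1} and $0<h_1<\infty$, then $h_2\le h_1\liminf_n b_1(n)/b_2(n)$.
\end{itemize}
In particular, if two RWRS satisfying \textbf{B1} are isomorphic and their scenery entropies are positive and finite, then $h_1b_1(n)\sim h_2b_2(n)$. Moreover, an RWRS satisfying \textbf{B2} with $h>0$ is not Bernoulli.
\end{corollary}

\begin{remark}
Bernoulli shifts over $\ZZ^d$ are classified by entropy \cite{OW}. So for a fixed walk satisfying \textbf{B2}, such as the planar simple random walk, two RWRS with i.i.d.\ sceneries are isomorphic if and only if the sceneries have the same entropy.
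\end{remark}

The next theorem shows that \textbf{B1} is the weakest tail bound under which these statements hold.

\begin{theorem}\label{thm:sharp}
Let $\Lambda:[2,\infty)\to[1,\infty)$ tend to infinity. There is a symmetric recurrent random walk on $\ZZ$, with $H(\xi)<\infty$ and
\[
\PP(|\xi|>r)\le\Lambda(r)/\log^2r\qquad(r\ge2),
\]
whose RWRS with any finite-valued i.i.d.\ scenery is isomorphic to the Bernoulli shift of entropy $H(\xi)$.
\end{theorem}

\section{The range of the random walk}\label{sec:range}

Let $l(n,x)=\#\{0\le t<n:S_t=x\}$ be the local time. Our first result says that a set of sites where the walk spends little time is a small part of the range. It replaces the limit theorems for local times used in \cite{Aar,DK}.

\begin{theorem}\label{thm:local}
Let $B$ be a random subset of $R(n)$, having any joint law with the walk. If $\EE\sum_{x\in B}l(n,x)\le\rho n$, then $\EE\#B\le3\rho^{1/3}b(n)$.
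\end{theorem}

It yields the F\"olner property in mean for every recurrent walk. Almost sure versions for particular walks are in \cite{DK,DGK}.

\begin{corollary}\label{cor:folner}
For every $v\in\ZZ^d$ we have $\EE\#\{x\in R(n):x+v\notin R(n)\}=o(b(n))$. For every finite partition $\beta$ of $Y$,
\begin{equation}\label{eq:smb}
\EE\int\big|\log\nu(\beta_{R(n)}(y))+h(\cS,\beta)\#R(n)\big|\,\rd\nu=o(b(n)).
\end{equation}
In particular $\EE H(\beta_{R(n)})=(h(\cS,\beta)+o(1))\,b(n)$.
\end{corollary}

To state the main result of this section, fix $J\ge0$, $n\ge2^J$ and a power of two $L\ge2^J$. We refer to the $2^J$-blocks of $[0,n)$ as \emph{cells}. Give each $L$-block a uniform label in $\{1,2\}$, independently of the other labels and of the walk. Put $K_J=\sum_{j\ge J}\kappa_j$.

\begin{theorem}\label{thm:sample}
Assume \textbf{B2}. There are $p>0$ and a random union of cells $\Theta$, independent of the walk and the labels, with $\PP(t\in\Theta)=2p$ for all $t\in[0,n)$ and with the following properties.
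\begin{itemize}
\item[(i)] Let $\Theta_i$ be the part of $\Theta$ with label $i$, and let $l_i(x)=p^{-1}\#\{t\in\Theta_i:S_t=x\}$. Then for $i=1,2$,
\[
\EE\sum_x|l_i(x)-l(n,x)|\le2n\Big(\frac{g(L)}{g(n)}+2K_J\Big)^{1/2}.
\]
\item[(ii)] Let $t_1<t_2<\dots$ be the left endpoints of the cells of $\Theta$, and let $\Pi=(S_{t_k}-S_{t_1})_k$. Then $H(\Pi\mid\Theta)\le2K_Jb(n)$, and the expected number of cells of $\Theta$ is at most $2K_Jb(n)/H(\xi)$.
\end{itemize}
\end{theorem}

Thus, for large $J$ and $g(L)$ small compared with $g(n)$, each half of $\Theta$ sees almost all of the range. Yet the positions of the cells carry little information compared with $b(n)$.

\subsection{Auxiliary results}
Let $\tau$ be the first return time to $0$, and put $r(t)=\PP(\tau>t)$ and $G(n)=\sum_{t<n}\PP(S_t=0)$. By time reversal, $r(t)$ is the probability that $S_t$ is a new site. Hence
\[
b(n)=\sum_{t<n}r(t)=\EE(\tau\wedge n).
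\]
Since $r$ decreases to $0$, the sequence $g$ is nondecreasing and unbounded, with $g(1)=1$ and $g(2n)\le2g(n)$.

Decomposing at the last visit to $0$ gives $\sum_{k\le t}\PP(S_k=0)r(t-k)=1$. Summing over $t<n$,
\begin{equation}\label{eq:renewal}
\sum_{k<n}\PP(S_k=0)\,b(n-k)=n .
\end{equation}
Applying this at $n$ and at $2n$, we obtain
\begin{equation}\label{eq:Gg}
g(n)\le G(n)\le2g(n).
\end{equation}
We also use that $H(S_n)$ is nondecreasing and subadditive in $n$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lem:green}
If $d=2$, then $g(n)=O(\log n)$. If $d=1$, then $g(n)=O(\sqrt n)$, and $g(n)=o(\sqrt n)$ when $\EE\xi^2=\infty$. Moreover, if $d=1$, $M\ge1$ and $q=\PP(|\xi|>M)>0$, then
\begin{equation}\label{eq:green}
\frac{g(n)}{\sqrt n}\le C\Big((nq)^{-1/3}+\frac1{M\sqrt q}\Big),
\end{equation}
where $C$ does not depend on $n$ or $M$.
\end{lemma}

\begin{lemma}\label{lem:tail}
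Under \textbf{B1}, $H(S_n)=O(\sqrt n)$ and \textbf{B2} holds.
\end{lemma}

The last auxiliary result provides block lengths that suit two walks at once.

\begin{lemma}\label{lem:L}
Consider two walks which either both satisfy \textbf{B1}, or have the same law and satisfy \textbf{B2}. There are powers of two $L_n\to\infty$ such that
\[
g_2(L_n)=o(g_2(n))\qquad\text{and}\qquad\frac n{L_n}H(S^{(1)}_{L_n})=o(b_1(n)+b_2(n)).
\]
\end{lemma}
\begin{proof}
By a diagonal argument it is enough to achieve, for each fixed $\eta\in(0,1)$, the second relation together with $g_2(L_n)\le\eta g_2(n)$. For large $n$, let $L=L_n$ be the largest power of $2$ satisfying this inequality. Then $L\to\infty$, $L<n$ and $g_2(L)>\eta g_2(n)/2$. Therefore
\[
\frac nL\le\frac2\eta\,\frac{b_2(n)}{b_2(L)},
\]
and we are done if $H(S_L^{(1)})=o(b_2(L))$. For walks with the same law this holds because $\kappa_j\to0$. Under \textbf{B1} it holds by Lemmas \ref{lem:green} and \ref{lem:tail}, unless the second walk is one-dimensional with finite variance.

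In that case the second walk is centred, so $b_2(n)=O(\sqrt n)$ by Doob's inequality. Thus $g_2(n)\asymp\sqrt n$, and $n/L$ is bounded. The claim follows from $H(S^{(1)}_L)=o(b_1(L))$ and $b_1(L)\le b_1(n)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local} and Corollary \ref{cor:folner}}
\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\eta>0$ and $k=\lfloor\eta g(n)\rfloor$. Suppose that a site is first visited at time $t<n$, and put $s=n-t$. Its local time is at most $k$ only if the next $k$ return times add up to at least $s$. Truncate each of them at $s$ and apply Markov's inequality. The conditional probability of this event is then at most
\[
\min\{1,\,kb(s)/s\}\le\min\{1,\,\eta n/s\}\le\sqrt{\eta n/s}.
\]
Now $r(t)$ is nonincreasing and $\sqrt{\eta n/(n-t)}$ is increasing in $t$. Chebyshev's sum inequality gives
\[
\EE\#\{x\in R(n):l(n,x)\le\eta g(n)\}\le\sum_{t<n}r(t)\sqrt{\frac{\eta n}{n-t}}\le\frac{b(n)}n\sum_{s=1}^n\sqrt{\frac{\eta n}s}\le2\sqrt\eta\,b(n).
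\]
The expected number of other sites in $B$ is at most $\rho n/(\eta g(n))=\rho b(n)/\eta$. Take $\eta=\rho^{2/3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:folner}]
Let $B=\{x\in R(n):x+v\notin R(n)\}$. By the Markov property,
\[
\EE\sum_{x\in B}l(n,x)=\sum_{t<n}\PP(S_t+v\notin R(n))\le\sum_{s=1}^n\PP(v\notin R(s))=o(n).
\]
So Theorem \ref{thm:local} gives the first claim. For \eqref{eq:smb}, take expectations in \eqref{eq:kieffer} with $F=R(n)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sample}}
We take for $\Theta$ a fractal percolation. Part (i) is then a second moment computation of the usual kind for percolation on a tree; compare \cite{Lyo}.

Write $H_j=H(S_{2^j})$ and $v_j=g(2^j)/\kappa_j$. Then
\begin{equation}\label{eq:v}
\frac{g(2^j)}{v_j}=\kappa_j=\frac{v_jH_j}{2^j}.
\end{equation}
Since $v_j^2=g(2^j)\,2^j/H_j$ and $H_{j+1}\le2H_j$, the sequence $v_j$ is nondecreasing and unbounded. Put
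\[
\pi_j=\min\{1,\,v_j/g(n)\}.
\]
For each $j\ge J$ and each dyadic interval of length $2^j$, toss an independent coin with success probability $\pi_j/\pi_{j+1}$. An interval is \emph{kept} if its own coin and the coins of all larger dyadic intervals containing it succeed. As $\pi_j=1$ for large $j$, an interval of length $2^j$ is kept with probability $\pi_j$. Let $\Theta$ be the union of the kept intervals of length $2^J$, intersected with $[0,n)$. Put $p=\pi_J/2$.

\smallskip
\noindent\emph{Proof of (i).} Let $\chi_t=p^{-1}\mathbf 1\{t\in\Theta_i\}$, so that $\EE\chi_t=1$. Given $s,t<n$, let $j\ge J$ be least such that $s$ and $t$ lie in one dyadic interval of length $2^j$. Then $\PP(s,t\in\Theta)=\pi_J^2/\pi_j$. So $\EE\chi_s\chi_t$ equals $2/\pi_j$ if $s,t$ lie in one $L$-block, and $1/\pi_j$ otherwise. Since $1/\pi_j-1\le g(n)/v_j$,
\[
\operatorname{Cov}(\chi_s,\chi_t)\le\mathbf 1\{|s-t|<L\}+2\sum_{j\ge J}\frac{g(n)}{v_j}\mathbf 1\{|s-t|<2^j\}.
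\]
By \eqref{eq:Gg}, the sum of $\PP(S_s=S_t)$ over the pairs $s,t<n$ with $|s-t|<k$ is at most $4ng(k)$. Using the independence of $\chi$ and the walk, and then \eqref{eq:v},
\[
\EE\sum_x\big(l_i(x)-l(n,x)\big)^2=\sum_{s,t<n}\PP(S_s=S_t)\operatorname{Cov}(\chi_s,\chi_t)\le4n\big(g(L)+2K_Jg(n)\big).
\]
Only sites of $R(n)$ contribute. The Cauchy--Schwarz inequality and $b(n)g(n)=n$ now give (i).

\smallskip
\noindent\emph{Proof of (ii).} Given $\Theta$, the entropy of $\Pi$ is $\sum_kH(S_{t_{k+1}-t_k})$. Assign to the pair $(t_k,t_{k+1})$ the smallest dyadic interval containing both times. This interval is kept, and its length $2^j$ satisfies $2^J<2^j\le2n$. The pair contributes at most $H_j$. No interval is assigned to two pairs, because $t_k$ is the last endpoint in its left half.

At most $2n/2^j$ dyadic intervals of length $2^j\le 2n$ meet $[0,n)$. Hence, by \eqref{eq:v},
\[
H(\Pi\mid\Theta)\le\sum_{j>J}\frac{2n}{2^j}\,\frac{v_j}{g(n)}\,H_j\le2K_Jb(n).
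\]
In the same way, the expected number of cells is at most $2n\pi_J/2^J\le2b(n)\kappa_J/H_J$. Finally, $H_J\ge H(\xi)>0$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We will use the following approximation. Let $\alpha$ be a countable partition of $Z$ and let $\theta>0$. There are $k$, a finite partition $\beta$ of $Y$ and a function $f$ such that
\begin{equation}\label{eq:approx}
m\big\{(w,y):\ \alpha(w,y)\ne f(w_{-k},\dots,w_k,\beta(y))\big\}<\theta .
\end{equation}
For a function $f$ on $Z$, we call $(f\circ T^t)_{0\le t<n}$ the $f$-name.

\subsection{Proof of part (a)}
We follow the counting scheme of \cite{Aar,DK}. Write $\KK=\KK_{\BB_\Omega}(\alpha,n,\epsilon)$. Call an atom of $\beta_{R(n)}$ \emph{typical} if the logarithm of its measure is within $\delta b(n)$ of $-h(\cS,\beta)\#R(n)$. By \eqref{eq:smb}, the total measure of the typical atoms tends to $1$ in probability.

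\smallskip
\noindent\emph{Upper bound.} Fix $\epsilon$ and $\theta$, and take $f,\beta$ as in \eqref{eq:approx}. Let $Y_w$ be the set of $y$ for which the $\alpha$-name and the $f$-name of $(w,y)$ differ in fewer than $\epsilon n/2$ places. Two applications of Markov's inequality show that $\nu(Y_w)>1-\epsilon/2$ with probability at least $1-4\theta/\epsilon^2$.

Given $w$, the $f$-name is constant on each atom of $\beta_{R(n)}$. So the points of $Y_w$ in one atom lie in a single $\epsilon$-ball. Counting the typical atoms, we get
\[
\PP\big(\log\KK>h\,\#R(n)+\delta b(n)\big)\le4\theta/\epsilon^2+o(1).
\]
Here $\theta$ is arbitrary, so this probability tends to $0$.

\smallskip
\noindent\emph{Lower bound.} The variable $(h-h(\cS,\beta))\#R(n)/b(n)$ has mean $h-h(\cS,\beta)$, which can be made arbitrarily small. It is therefore enough to prove the lower bound with $h(\cS,\beta)$ in place of $h$, for a fixed finite $\beta$.

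Let $\theta\in(0,1)$. As $\alpha$ generates, some function $f$ of $(\alpha\circ T^t)_{|t|\le k}$ equals $\beta(y)$ outside a set of measure $\theta^2$. Let $Y_w$ now be the set of $y$ for which the $f$-name differs from the colour sequence $(\beta(\cS_{S_t}y))_{t<n}$ in at most $\theta n$ places. Then $\nu(Y_w)\ge3/4$ with probability at least $1-4\theta$.

Let $\epsilon<\theta/(8k+4)$ and let $n$ be large. The $f$-names of two points in one $\epsilon$-ball differ in at most $2\epsilon n(2k+1)+2k\le\theta n$ places. If both points come from $Y_w$, their colour sequences differ in at most $3\theta n$ places. Their colourings of $R(n)$ then differ in at most $D$ sites, where $D$ is the largest size of a subset of $R(n)$ with total local time at most $3\theta n$. By Theorem \ref{thm:local}, $\EE D\le5\theta^{1/3}b(n)$.

Put $\lambda=\theta^{-1/6}$. The part of $Y_w$ covered by one ball meets at most
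\[
\sum_{i\le D}\binom{\#R(n)}i(\#\beta)^i\le e^{Q},\qquad Q:=\lambda D+\#\beta\,e^{-\lambda}\,\#R(n),
\]
atoms of $\beta_{R(n)}$. Suppose that $Y_w$ and the union of the typical atoms both have measure at least $3/4$. Then a cover as in the definition of $\KK$ covers a part of their intersection of measure at least $1/4$. Hence
\[
\log\KK\ge h(\cS,\beta)\#R(n)-\delta b(n)-Q-\log4 .
\]
Since $\EE Q/b(n)\le5\theta^{1/6}+\#\beta\,e^{-\lambda}$ tends to $0$ with $\theta$, and $\delta$ is arbitrary, part (a) follows. \qed

\subsection{Proof of part (b)}
The proof consists of an upper bound for all partitions and a lower bound for a suitable one.

\begin{proposition}\label{prop:upper}
Suppose that $H(\xi)<\infty$ and $h<\infty$, and let $L_n\to\infty$. For every finite partition $\alpha$ of $Z$ and every $\epsilon>0$,
\[
W(\alpha,n,L_n,\epsilon)\le\frac n{L_n}H(S_{L_n})+(h+o(1))\,b(n).
\]
\end{proposition}
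\begin{proof}
Write $L=L_n$, and take $k,f,\beta$ as in \eqref{eq:approx} with $\theta=\epsilon/2$. Put $V_t=f\circ T^t$ if $[t-k-1,t+k]$ lies in one $L$-block, and let $V_t$ be a fixed symbol otherwise. For large $n$, the law of $V$ is within $\epsilon$ of that of the $\alpha$-name.

Let $\Sigma_L=(S_{iL})_{0\le iL\le n}$ and $U=(y,\Sigma_L)$. The restriction of $V$ to a block $A$ is a function of $U$ and of the jumps $(w_{t+1})_{t\in A}$. Given $U$, these groups of jumps are independent, since each is conditioned at most on its own sum. So the pair $(V,U)$ is allowed in the definition of $W$.

The word $V$ is a function of $w$ and of the colour sequence $\mathbf c=(\beta(\cS_{S_t}y))_{t<n}$. As $w$ and $y$ are independent,
\[
I(V;U)\le I(w;U)+I(\mathbf c;U\mid w)=H(\Sigma_L)+H(\mathbf c\mid w)=\lfloor n/L\rfloor H(S_L)+\EE H(\beta_{R(n)}).
\]
Now apply Corollary \ref{cor:folner}.
\end{proof}

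\begin{proposition}\label{prop:lower}
Assume \textbf{B2}. Let $\beta$ be a finite partition of $Y$ and let $\delta>0$. There are a finite partition $\alpha$ of $Z$ and $\epsilon>0$ such that, whenever $L_n\to\infty$ and $g(L_n)=o(g(n))$,
\[
W(\alpha,n,L_n,\epsilon)\ge(h(\cS,\beta)-\delta)\,b(n)\qquad\text{for all large }n.
\]
\end{proposition}
\begin{proof}
We will choose $J$ large, and then $M$ large and $\epsilon$ small. Let $\alpha$ record the colour $\beta(y)$ together with the jump $w_1$, where all jumps with $|w_1|>M$ are recorded by a single symbol. Put
\[
\theta=2^J\big(\epsilon+\PP(|\xi|>M)\big).
\]
Let $n$ be large, so that $n\ge2^J$ and $L=L_n\ge2^J$. Let $(V,U)$ be any pair allowed in the definition of $W(\alpha,n,L,\epsilon)$. The plan is to show that $V$ almost determines the scenery seen by a conditionally independent copy of itself.

\smallskip
\noindent\emph{Step 1: splicing.}
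Let $V'$ be a copy of $V$ which is conditionally independent of $V$ given $U$. Independently of $(U,V,V')$, choose the labels and the set $\Theta$ of Theorem \ref{thm:sample}. Define
\[
V''=V\ \text{ on the blocks with label }1,\qquad V''=V'\ \text{ on the blocks with label }2 .
\]
The blocks are independent given $U$. So, for every value of the labels and of $\Theta$, the word $V''$ has the same law as $V$.

Fix a coupling of $V$ with a point $z\in Z$ of law $m$, such that the expected $\bar d_n$-distance between $V$ and the $\alpha$-name of $z$ is at most $\epsilon$. Using the conditional law of $z$ given $V$, and fresh randomness, draw $z'=(w',y')$ from $V'$ and $z''=(w'',y'')$ from $V''$. Then:
\begin{itemize}
\item each of $(V',z')$ and $(V'',z'')$ has the law of $(V,z)$;
\item $(V,V',z')$ is independent of the labels and $\Theta$, and so is $(V'',z'')$;
\item $V$ and $z'$ are conditionally independent given $U$.
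\end{itemize}
Primes and double primes will mark the objects attached to $z'$ and $z''$. Let $\mathbf c'=(c'_t)_{t<n}$ be the colour sequence of $z'$. By the data processing inequality,
\begin{equation}\label{eq:dp}
I(V;U)\ge I(V;z')\ge I(V;\mathbf c'\mid w')=\EE H(\beta_{R(n)})-H(\mathbf c'\mid w',V).
\end{equation}
It remains to show that the last term is small.

\smallskip
\noindent\emph{Step 2: decoding.}
Call a cell \emph{bad for $z'$} if it contains a time $t$ at which $V'$ differs from the name of $z'$, or at which $|w'_{t+1}|>M$. Define \emph{bad for $z''$} in the same way, using $V''$. Let $N$ be the union of the cells that are bad for $z'$ or for $z''$. For each of the two points, the bad cells are independent of $\Theta$ and have expected total length at most $\theta n$. Therefore
\begin{equation}\label{eq:bad}
p^{-1}\,\EE\#(\Theta\cap N)\le4\theta n .
\end{equation}

Suppose that, besides $w'$, $V$, the labels and $\Theta$, we are told two further things: the list $\Pi''$ of relative positions of $S''$ at the cells of $\Theta$, and which cells of $\Theta$ lie in $N$. By Theorem \ref{thm:sample}(ii), their conditional entropy given $\Theta$ is at most
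\begin{equation}\label{eq:cost}
2K_J\Big(1+\frac{\log2}{H(\xi)}\Big)b(n).
\end{equation}

On the cells of $\Theta_1\setminus N$, the word $V$ gives the jumps and the colours of $z''$. On the cells of $\Theta_2\setminus N$, the points $z''$ and $z'$ have the same jumps and the same colours, and these jumps are known from $w'$. Using $\Pi''$, we therefore know $S''_t-S''_{t_1}$ for every $t\in\Theta\setminus N$. Put
\[
A''=\{S''_s:\ s\in\Theta_1\setminus N\},\qquad A'=\{S'_t:\ t\in\Theta_2\setminus N,\ S''_t\in A''\}.
\]
If $t\in\Theta_2\setminus N$, $s\in\Theta_1\setminus N$ and $S''_t=S''_s$, then $c'_t=c''_t=c''_s$, and this colour is written in $V_s$. So the data determine the set $A'$ and the colours of $y'$ on it.

The labels and $\Theta$ are independent of $(V,z')$, so conditioning on them does not change $H(\mathbf c'\mid w',V)$. We conclude that
\begin{equation}\label{eq:decode}
H(\mathbf c'\mid w',V)\le2K_J\Big(1+\frac{\log2}{H(\xi)}\Big)b(n)+\log\#\beta\cdot\EE\#(R'(n)\setminus A').
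\end{equation}

\smallskip
\noindent\emph{Step 3: few sites are missed.}
Let $\Delta'_i=\sum_x|l'_i(x)-l'(n,x)|$, and define $\Delta''_i$ likewise. Each visit of $S''$ to the complement of $A''$ during $\Theta_1$ happens at a time in $N$. Hence
\[
\sum_{x\notin A''}l''_2(x)\le\sum_{x\notin A''}l''_1(x)+\Delta''_1+\Delta''_2\le p^{-1}\#(\Theta_1\cap N)+\Delta''_1+\Delta''_2 .
\]
If $t\in\Theta_2$ and $S'_t\notin A'$, then $t\in N$ or $S''_t\notin A''$. Hence
\begin{align*}
\sum_{x\notin A'}l'(n,x)&\le\Delta'_2+p^{-1}\#(\Theta_2\cap N)+\sum_{x\notin A''}l''_2(x)\\
&\le p^{-1}\#(\Theta\cap N)+\Delta'_2+\Delta''_1+\Delta''_2 .
\end{align*}
Theorem \ref{thm:sample}(i) applies to each of the two walks separately. Together with \eqref{eq:bad}, it bounds the expectation of the right side by $\rho n$, where
\[
\rho=4\theta+6\big(g(L)/g(n)+2K_J\big)^{1/2}.
\]
By Theorem \ref{thm:local}, $\EE\#(R'(n)\setminus A')\le3\rho^{1/3}b(n)$.

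Combining this with \eqref{eq:dp}, \eqref{eq:decode} and Corollary \ref{cor:folner}, we obtain, uniformly in $(V,U)$,
\[
\frac{I(V;U)}{b(n)}\ge h(\cS,\beta)-2K_J\Big(1+\frac{\log2}{H(\xi)}\Big)-3\rho^{1/3}\log\#\beta-o(1).
\]
By \textbf{B2}, $K_J\to0$ as $J\to\infty$. Choose $J$, and then $M$ and $\epsilon$, so that the two error terms add up to less than $\delta/2$ once $g(L)/g(n)$ is small enough.
\end{proof}

Admissible sequences exist by Lemma \ref{lem:L}, applied to two copies of the walk. For such a sequence, Proposition \ref{prop:lower} gives $\underline\WW\ge h$. If $h<\infty$, Proposition \ref{prop:upper} gives $\overline\WW\le h$. This completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Proof of Corollary \ref{cor:main}}
Part (a) and the last assertion follow from Theorem \ref{thm:main}(b) and Lemma \ref{lem:inv}.

Under \textbf{A1} or \textbf{A2} we have $G(n)\sim c^{-1}\log n$; see \cite{DK}. So \eqref{eq:renewal} and Karamata's Tauberian theorem give $b(n)\sim cn/\log n$. Also $\EE|\xi|^{1/2}<\infty$. Hence \textbf{B1} holds, and $H(S_L)=O(\log L)$ by \eqref{eq:gibbs} below and Jensen's inequality. Any sequence of powers of two $L_n\asymp\log^2n$ is therefore admissible for all of these walks, and
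\[
\WW\big(T;\mathbf L,n/\log n\big)=c\,h(\cS).
\]
Lemma \ref{lem:inv} gives (b).

For (c), take $L_n$ from Lemma \ref{lem:L}. Let $\beta$ be a finite partition of the second scenery, and take $\alpha,\epsilon$ from Proposition \ref{prop:lower} for $T_2$. Lift $\alpha$ to the first system and apply Proposition \ref{prop:upper} there. For large $n$,
\[
\big(h(\cS^{(2)},\beta)-\delta\big)\,b_2(n)\le h_1b_1(n)+o\big(b_1(n)+b_2(n)\big).
\]
Divide by $b_2(n)$ and take the lower limit. As $\beta$ and $\delta$ are arbitrary, (c) follows. For isomorphic systems, apply (c) in both directions. \qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:example}

Recurrent walks with rare, very large jumps go back to Shepp \cite{She}. We make the jumps so large that each one lands on what is effectively a fresh scenery. Replacing $\Lambda(r)$ by its minimum with $1+\sqrt{\log r}$, we may assume that the tail bound implies $\EE\log(1+|\xi|)<\infty$. It then implies $H(\xi)<\infty$, by \eqref{eq:gibbs} below.

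\subsection{The walk}
For $k\ge1$, a jump has \emph{type} $k$ with probability $q_k$, and is then uniform on $\{-M_k,\dots,M_k\}$. With the remaining probability it has type $0$ and equals $0$. Let $\xi^{[k]}$ equal $\xi$ if the type is at most $k$, and $0$ otherwise. Start with $q_1=1/2$ and $M_1=n_1=1$.

Let $k\ge2$, and suppose that the earlier parameters have been chosen. In terms of $q_k$, which we choose in a moment, put
\[
n_k=\lceil k/q_k\rceil,\qquad\rho_k=\lceil kM_{k-1}\sqrt{n_k}\rceil,\qquad M_k=\lceil e^{k\rho_k}\rceil .
\]
Then $q_k\log^2M_k\le C_k$, where $C_k$ depends only on $k$ and $M_{k-1}$. Choose $r_k\ge2$ such that $\Lambda(r)\ge2C_k$ for $r\ge r_k$. The walk with jump $\xi^{[k-1]}$ is symmetric with bounded jumps, hence recurrent. Choose $N_k$ such that its expected number of visits to $0$ before time $N_k$ is at least $k$. Finally, choose $0<q_k\le q_{k-1}/2$ so small that
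\[
2q_k\max\{\log^2r_k,\ N_k^2,\ kn_{k-1}\}\le1 .
\]

A jump has type at least $k$ with probability at most $2q_k$. Comparing with $\xi^{[k-1]}$, we get $G(N_k)\ge k-2q_kN_k^2\ge k-1$. So the walk is recurrent.

Let $r\ge2$ and $M_{k-1}\le r<M_k$. Then $\PP(|\xi|>r)\log^2r\le2q_k\log^2r$. This is at most $1$ if $r\le r_k$, and at most $2C_k\le\Lambda(r)$ otherwise. So the tail bound holds.

\subsection{The Bernoulli property}
We use the following results of Ornstein \cite{Orn}. A finite-valued stationary process $(X_t)$ is isomorphic to a Bernoulli shift if it is very weak Bernoulli, that is, if
\[
\inf_n\ \EE\,\bar d_n\big(\operatorname{law}(X_{[0,n)}\mid X_{(-\infty,0)}),\ \operatorname{law}(X_{[0,n)})\big)=0 .
\]
A system generated by an increasing sequence of Bernoulli factors is Bernoulli. Bernoulli shifts of equal entropy are isomorphic.

Let the scenery $y=(y_x)$ be i.i.d.\ with values in a finite set $A$. Let $\alpha_M$ record $y_0$ and the jump $w_1$, with a single symbol for all jumps with $|w_1|>M$. By recurrence, the factors generated by the $\alpha_M$ increase to the whole system. The partition according to $(w_1,y_0)$ is a generator, so
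\[
h(T)=\lim_n\frac{nH(\xi)+H(y_0)\,b(n)}n=H(\xi).
\]
It is thus enough to show that each $\alpha_M$-process is very weak Bernoulli.

The past of this process is a function of $y$ and $(w_i)_{i\le0}$. Given these, the law of the name depends only on $y$. By convexity of $\bar d_n$ and the triangle inequality, it suffices to construct, for $n=n_k$, a random word $\widetilde V$ independent of $y$ whose expected distance from the name tends to $0$ as $k\to\infty$.

Let $\Gamma$ record the types of the first $n$ jumps and the values of those whose type is not $k$. Let $t_1<\dots<t_s$ be the indices of the jumps of type $k$, and put $t_1=n$ if $s=0$. Let $E$ be the event that none of the first $n$ jumps has type greater than $k$, and that the walk with jumps $\xi^{[k-1]}$ stays in $[-\rho_k/2,\rho_k/2]$ up to time $n$. This event is determined by $\Gamma$. By Kolmogorov's inequality,
\[
\PP(E^c)\le2n_kq_{k+1}+4/k^2\longrightarrow0 .
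\]

Let $B_i=(y_{S_{t_i}+x})_{|x|\le\rho_k}$ be the pattern around the $i$-th landing point. On $E$, the vector $(\Gamma,B_1,\dots,B_s)$ determines the name at all times $t\ge t_1$ other than the times $t_i-1$. So there is a word $V=F(\Gamma,B_1,\dots,B_s)$ whose expected distance from the name is at most
\[
\PP(E^c)+\frac{\EE t_1}n+\frac{\EE s}n\le\PP(E^c)+\frac1k+q_k\longrightarrow0 .
\]

Let $\lambda$ be the law of $(y_x)_{|x|\le\rho_k}$. Let $\lambda_x^y$ be the empirical law of the patterns of $y$ of radius $\rho_k$ centred in $x+[-M_k,M_k]$. Patterns with centres more than $2\rho_k$ apart are independent. Hence $\lambda_x^y(a)$ has mean $\lambda(a)$ and variance at most $(4\rho_k+1)\lambda(a)/M_k$. By the Cauchy--Schwarz inequality,
\[
\EE\|\lambda_x^y-\lambda\|_{\mathrm{TV}}\le\Big(\frac{(4\rho_k+1)(\#A)^{2\rho_k+1}}{M_k}\Big)^{1/2}=:\zeta_k .
\]
Since $M_k\ge e^{k\rho_k}$, we have $k\zeta_k\to0$.

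Given $y$ and $\Gamma$, draw the jumps of type $k$ one at a time. Conditionally on what has been drawn before, $B_i$ has law $\lambda_x^y$ with $x=S_{t_i-1}$. Couple it optimally with a pattern $\widetilde B_i$ of law $\lambda$. Given $(y,\Gamma)$, the $\widetilde B_i$ are then i.i.d.\ with law $\lambda$. The position $S_{t_i-1}$ is independent of $y$ given $\Gamma$, so
\[
\PP(B_i\ne\widetilde B_i\text{ for some }i)\le\zeta_k\,\EE s\le(k+1)\zeta_k\longrightarrow0 .
\]
The word $\widetilde V=F(\Gamma,\widetilde B_1,\dots,\widetilde B_s)$ has the required properties. \qed

\appendix
\section{Proofs of auxiliary results}

\begin{proof}[Proof of Lemma \ref{lem:green}]
Let $\phi$ be the characteristic function of $\xi$, and let $\psi(t)=\EE(1-\cos t\cdot\xi)$. The support of $\xi$ generates $\ZZ^d$, so $\psi(t)\ge|t|^2/C$ on $[-\pi,\pi]^d$ \cite[P7.5]{Spi}. Let $n\ge2$ and $\lambda=1-1/n$. By \eqref{eq:Gg}, Fourier inversion and the inequality $\operatorname{Re}(1/z)\le1/\operatorname{Re}z$ for $\operatorname{Re}z>0$,
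\[
g(n)\le C\sum_{k\ge0}\lambda^k\PP(S_k=0)\le C\int_{[-\pi,\pi]^d}\operatorname{Re}\frac{\rd t}{1-\lambda\phi(t)}\le C\int_{[-\pi,\pi]^d}\frac{\rd t}{n^{-1}+\psi(t)} .
\]
This gives the bounds $O(\log n)$ and $O(\sqrt n)$. If $d=1$ and $\EE\xi^2=\infty$, then $\psi(t)/t^2\to\infty$ as $t\to0$, by Fatou's lemma. Substituting $t=s/\sqrt n$ and using dominated convergence gives $g(n)=o(\sqrt n)$.

For \eqref{eq:green}, note that $C\psi(t)\ge t^2+q\,\EE(1-\cos t\xi\mid|\xi|>M)$. By Jensen's inequality,
\[
g(n)\le C\sup_{x>M}\int_0^\infty\frac{\rd t}{n^{-1}+t^2+q(1-\cos tx)} .
\]
On $[0,\pi/x]$ we have $1-\cos tx\ge2t^2x^2/\pi^2$, so this interval contributes at most $C\sqrt n/(x\sqrt q)$. Elsewhere we bound the integrand by
\[
f(t)\,q^{-1/3}(1-\cos tx)^{-1/3},\qquad f(t)=(n^{-1}+t^2)^{-2/3}.
\]
The function $f$ is decreasing, and $(1-\cos tx)^{-1/3}$ has integral $C/x$ over each interval $[i\pi/x,(i+1)\pi/x]$. So the remaining contribution is at most
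\[
Cq^{-1/3}\sum_{i\ge1}\frac{f(i\pi/x)}x\le Cq^{-1/3}\int_0^\infty f(t)\,\rd t\le Cq^{-1/3}n^{1/6}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
Gibbs' inequality, with reference weights proportional to $(1+|x|)^{-d-1}$, gives
\begin{equation}\label{eq:gibbs}
H(S_n)\le C+C\,\EE\log(1+|S_n|).
\end{equation}
Let $Q(u)=\PP(\log(1+|\xi|)>u)$, so that $Q(u)\le C/u^2$ for $u\ge1$. Since $1+|S_n|\le n\max_{i\le n}(1+|w_i|)$,
\begin{equation}\label{eq:H}
H(S_n)\le C\Big(1+\log n+\sum_{u\ge2}\min\{1,nQ(u)\}\Big)\le C\sqrt n .
\end{equation}
If $d=2$, then $\kappa_j^2\le C(j+1)2^{-j/2}$ by Lemma \ref{lem:green}, and \textbf{B2} follows.

Let $d=1$, and put $\gamma(n)=g(n)/\sqrt n\le C$. Call an integer $u\ge2$ \emph{heavy} if $Q(u)\ge u^{-3}$. The other integers contribute $O(n^{1/3})$ to \eqref{eq:H}. Let $u_1$ be the least heavy integer, and let $u_{i+1}$ be the least heavy integer greater than $u_i^2$. This sequence may be finite or empty. Put
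\[
e_i(n)=n^{-1/2}\sum_{u=u_i}^{u_i^2}\min\{1,nQ(u)\}.
\]
Then $H(S_n)/b(n)\le Cn^{-1/6}+C\sum_ie_i(n)\gamma(n)$. So it suffices to prove that
\begin{equation}\label{eq:goal}
\sum_i\ \sum_{n=1,2,4,\dots}\sqrt{e_i(n)\gamma(n)}<\infty .
\end{equation}

Fix $i$ and write $x=nQ(u_i)$. For $u\ge u_i$ we have $nQ(u)\le\min\{x,Cn/u^2\}$. Therefore
\[
e_i(n)\le\min\{C,\ C\sqrt x,\ u_i^2/\sqrt n\}.
\]
The last of these bounds settles $i=1$. Let $i\ge2$.

For heavy $u$, \eqref{eq:green} with $M=e^u-1$ gives $\gamma(n)\le C\big((nQ(u))^{-1/3}+u^{3/2}e^{-u}\big)$. Apply this to $u_i$ and to $u_{i-1}$, and note that $Q(u_{i-1})/Q(u_i)\ge u_{i-1}^{-3}u_i^2/C\ge u_{i-1}/C$. With $\delta_i=u_i^{3/2}e^{-u_i}$ and $a_i=u_{i-1}^{-1/3}$, we obtain
\[
\gamma(n)\le C(x^{-1/3}+\delta_i)\qquad\text{and}\qquad\gamma(n)\le Ca_i(1+x^{-1/3}).
\]
If $x\le1$, the second bound gives $e_i(n)\gamma(n)\le Ca_ix^{1/6}$. If $x>1$, the two bounds together give $\gamma(n)\le C(a_i^{1/2}x^{-1/6}+\delta_i)$, and so
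\[
e_i(n)\gamma(n)\le Ca_i^{1/2}x^{-1/6}+C\delta_iu_i^2/\sqrt n .
\]
As $n$ runs over the powers of $2$, $x$ runs over a geometric progression. The inner sum in \eqref{eq:goal} is therefore at most $C(a_i^{1/4}+u_i\delta_i^{1/2})$. This is summable in $i$, because $u_i\ge2^{2^{i-1}}$.
\end{proof}

\end{document}
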